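\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\geta}{{\bar\eta}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
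\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\title{Specialization of \'etale covers beyond the prime-to-$p$ case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^n$ be a smooth projective scheme over a $p$-adic ring of integers, with $p$ large in terms of $n$ and the degree of $X$.
We study the Galois \'etale covers of its generic fiber whose degree is divisible by $p$ but not by $p^2$.
This is the first case left open by Grothendieck's specialization theorem.
If such a cover does not fiber over a curve of genus at least two, we show that the subgroup which is lost in the special fiber is trivial, $\ZZ/p$, $\SL_2(\FF_p)$ or $\PSL_2(\FF_p)$.
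If its group is nonabelian and simple, the cover has good reduction unless the group is $\PSL_2(\FF_p)$ or the cover comes from an orbicurve.
Both statements fail for degrees divisible by $p^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $K$ be a finite extension of the maximal unramified extension of $\QQ_p$, with ring of integers $\cO_K$ and residue field $k=\overline{\FF}_p$.
Let $X$ be a connected smooth projective $\cO_K$-scheme, with geometric generic fiber $X_\geta$ and special fiber $X_s$.
Every finite \'etale cover of $X_s$ lifts uniquely to $X$.
This gives the surjective \emph{specialization map}
\[
\spe\colon \pi_1(X_\geta)\longrightarrow\pi_1(X_s),
\]
which is the basic link between fundamental groups in characteristic $0$ and in characteristic $p$.

Let $Y\to X_\geta$ be a connected finite \'etale Galois cover with group $G$, or a \emph{$G$-cover} for short.
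We call the image of $\ker(\spe)$ in $G$ its \emph{vanishing subgroup}.
The cover has \emph{good reduction} if this subgroup is trivial, that is, if $Y$ comes from an \'etale cover of $X_s$.
The classical criterion is the following.

\begin{theorem}[Grothendieck {\cite[Exp.~X, Cor.~3.9]{SGA1}}]\label{grothendieck}
If $p\nmid|G|$, then every $G$-cover has good reduction.
\end{theorem}

This leaves the wild part of the kernel of $\spe$ undetermined.

\begin{question}\label{question}
Which covers of degree divisible by $p$ have bad reduction, and what are their vanishing subgroups?
\end{question}

The first case is that where $p$ divides $|G|$ exactly once.
For curves, it was taken up by Raynaud \cite{Ray99}, and bad reduction is common there: a fixed curve of genus at least two has such covers for every $p$, with arbitrarily large vanishing subgroups (Example~\ref{ex-easy}).
These examples can be pulled back to any variety that maps onto the curve with connected fibers.
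Our first main result says that, for large $p$, very little else can happen.

\begin{maintheorem}\label{main}
For all $n,d\ge1$ there is a number $p_0(n,d)\ge5$ with the following property.
Assume that $X$ is a closed subscheme of $\PP^n_{\cO_K}$ of degree at most $d$ and that $p>p_0(n,d)$.
Let $Y\to X_\geta$ be a $G$-cover with $p^2\nmid|G|$.
If $Y$ does not map onto a curve of genus at least two, then the vanishing subgroup is isomorphic to one of
\[
1,\qquad \ZZ/p,\qquad \SL_2(\FF_p),\qquad \PSL_2(\FF_p).
\]
\end{maintheorem}

The bound $p_0$ does not depend on $G$, on $Y$, or on the ramification of $K$.
For simple groups, we can also describe the covers that do map onto a curve.
We say that a $G$-cover \emph{comes from an orbicurve} if there is a faithful action of $G$ on a smooth projective curve $C$ of genus at least two and a $G$-equivariant surjection $Y\to C$ with connected fibers.
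In that case $Y$ is the pullback of $C$ along a morphism $X_\geta\to[C/G]$.

\begin{maintheorem}\label{main-simple}
Let $X$ and $p$ be as in Theorem~\ref{main}, and let $G$ be a nonabelian finite simple group with $p^2\nmid|G|$.
Then a $G$-cover of $X_\geta$ has good reduction unless it comes from an orbicurve or $G\simeq\PSL_2(\FF_p)$.
\end{maintheorem}

A variety over a number field has a smooth projective model at almost all places, so both theorems apply to it at almost all places.
For instance, we obtain the following extension of Theorem~\ref{grothendieck}.

\begin{maincorollary}\label{main-cor}
Let $V$ be a smooth projective geometrically connected variety over a number field, and assume that every finite \'etale cover of $V_{\overline\QQ}$ has first Betti number zero.
Then the following holds for all but finitely many primes $p$.
If $p^2\nmid|G|$ and $\PSL_2(\FF_p)$ is not a composition factor of $G$, then every $G$-cover of $V_{\overline\QQ}$ has good reduction at all places above $p$.
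\end{maincorollary}

The assumption on $V$ holds, for example, when $\pi_1(V(\CC))$ has Kazhdan's property (T) or is an irreducible lattice of higher rank.

The earlier criteria for nonabelian covers that are closest to ours concern curves.
Raynaud \cite{Ray99} proved good reduction for three-point covers with $p^2\nmid|G|$ that are defined over a field of small absolute ramification, and Obus \cite{Obu17} extended this to groups with cyclic Sylow $p$-subgroups.
Wewers \cite{Wew03} determined the structure of the three-point covers with $p^2\nmid|G|$ that have bad reduction.
In higher dimension, abelian covers are governed by the Picard scheme, whose $p$-torsion was studied by Raynaud \cite{Ray79}.
The bad reduction of congruence covers of Shimura varieties was used by Farb--Kisin--Wolfson \cite{FKW21} to bound essential dimensions.
We are not aware of an earlier classification of vanishing subgroups in dimension at least two.
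The shape of Theorem~\ref{main-simple} is that of the theorem of Corlette--Simpson \cite{CS08}, by which a Zariski dense representation of the fundamental group in $\SL_2(\CC)$ comes from an orbicurve or from a polydisk Shimura variety.
In our setting no linear representation is given, and the group $\PSL_2$ is part of the conclusion.

\subsection*{The exceptional cases}
All the groups in Theorem~\ref{main} occur, and neither of its assumptions on the cover can be dropped.

\begin{example}\label{ex-easy}
If $X$ is an abelian scheme of relative dimension $g\ge1$ or a curve of genus $g\ge1$, then $\Hh^1(X_\geta,\FF_p)$ has dimension $2g$, while $\Hh^1(X_s,\FF_p)$ has dimension at most $g$.
Hence some $\ZZ/p$-cover $Y_1$ has bad reduction.
Suppose that $X$ is a curve with $g\ge2$, and let $Y$ be the maximal abelian cover of $Y_1$ of exponent $\ell$, for a prime $\ell\ne p$.
Since $\ZZ/p$ acts nontrivially on $\Hh^1(Y_1,\FF_\ell)$, the vanishing subgroup of $Y\to X_\geta$ is a solvable group of order divisible by $p\ell$.
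\end{example}

\begin{example}\label{ex-shimura}
Let $V$ be a compact quaternionic Shimura surface attached to a real quadratic field $F$.
It satisfies the assumption of Corollary~\ref{main-cor}.
For every large prime $p$ that splits in $F$, it has covers with vanishing subgroups $\SL_2(\FF_p)$ and $\PSL_2(\FF_p)$.
For every large prime $p$ that is inert in $F$, it has a $\PSL_2(\FF_{p^2})$-cover with bad reduction.
Thus all three results above fail for groups whose order is divisible by $p^2$.
See Section~\ref{sec-example} for details.
\end{example}

\begin{remark}
Our answer to Question~\ref{question} is limited to the case $p^2\nmid|G|$, and our proof gives no explicit value for $p_0$.
We do not know whether $p_0$ can be chosen independently of $n$ and $d$.
If $X_s$ is a surface whose cotangent bundle has no big invertible subsheaf, then Theorems~\ref{main} and~\ref{main-simple} hold for every $p\ge5$ (Remark~\ref{rem-small-p}).
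\end{remark}

\subsection*{Strategy of the proof}
By the Lefschetz theorems, we may assume that $X$ has relative dimension two.
Let $\cY$ be the normalization of $X$ in a cover with bad reduction.
The inertia groups of the components of its special fiber have order $p$.
Unless they are normal in $G$, there are several components, and these cross over a closed subset $T\subset X_s$.
The proof has three steps.

First, the action of inertia defines a closed $1$-form on a cover of $X_s$, and we show that it vanishes along the curves in $T$.
This form is an instance of Kato's refined Swan conductor \cite{Kat89}.
For curves it is the deformation datum of \cite{Wew03}, and its zeros are accounted for by the vanishing cycles formula of \cite{Ray99}.

Second, we show that the curves in $T$ have a negative semidefinite intersection matrix when $p$ is large.
The form defines a foliation whose conormal bundle is pseudoeffective.
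As $p$ grows, such foliations approach foliations in characteristic $0$, to which the work of Demailly \cite{Dem02} and Touzet \cite{Tou13,Tou16} applies.
The degree of $T$ is not bounded, so $T$ itself does not pass to the limit.
We get around this with a congruence: the relevant intersection numbers are divisible by $p$ and greater than $-p$.

Third, a nef divisor of square zero on $T$ gives one nef class for each component of $\cY_s$, and these classes are mutually orthogonal.
By the Hodge index theorem, they differ by vertical divisors on a suitable model.
From these divisors we build an equivariant map from the special fiber to a curve over $k$.
Either the group acts nontrivially on the cohomology of this curve, and then $Y$ fibers over a curve in characteristic $0$, or it acts on a rational component, and then it maps to $\PGL_2(k)$.
The idea of producing a fibration from several disjoint classes of square zero goes back to Totaro \cite{Tot00} and Pereira \cite{Per06}.
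The vertical divisors play a role similar to that of the harmonic maps to trees of Gromov--Schoen \cite{GS92}.

\subsection*{Outline}
The three steps occupy Sections~\ref{sec-form}, \ref{sec-foliation} and~\ref{sec-curve}, respectively.
In Section~\ref{sec-proof}, we combine them to prove the main results, and we justify Example~\ref{ex-shimura}.

\subsection*{Notation and conventions}
We write $\pi$ for a uniformizer of $K$, and we fix an isomorphism $\overline K\simeq\CC$.
Cohomology is \'etale cohomology, and we ignore Tate twists.
The symbol $\equiv$ denotes numerical equivalence.
We use additive notation for $\QQ$-line bundles in intersection numbers and numerical equivalences.
A proper closed subset of a smooth projective surface is \emph{negative (semi)definite} if the intersection matrix of the integral curves that it contains is so.
We will often use that a numerically trivial line bundle on a projective $\overline\FF_p$-scheme is torsion \cite[Lem.~2.16]{Kee99}.

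\section{The differential form of a cover with bad reduction}\label{sec-form}
In this section, $X$ has relative dimension two and $Y\to X_\geta$ is a $G$-cover with $p^2\nmid|G|$.
We assume that its vanishing subgroup $N$ is nontrivial.

\subsection{The normalized model}\label{sec-model}
After enlarging $K$, we may assume that $Y$ and its $G$-action are defined over $K$, and that $Y/N$ extends to a finite \'etale cover of $X$.
Let $\rho\colon\cY\to X$ be the normalization of $X$ in $Y$.
By Epp's theorem \cite{Epp73}, we may enlarge $K$ further so that $\pi$ is a uniformizer at each generic point of the special fiber $\cY_s$.
Then $\cY_s$ is reduced.

Let $Y_i$, $i\in\Lambda$, be the irreducible components of $\cY_s$.
They are permuted transitively by $G$.
Let $I_i\subset G$ be the inertia group at the generic point of $Y_i$.
Since the ramification index is one, $|I_i|$ is the inseparable degree of $Y_i\to X_s$, which is a power of $p$.

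\begin{lemma}\label{inertia}
The groups $I_i$ generate $N$, and they are exactly the subgroups of $G$ of order $p$.
\end{lemma}
\begin{proof}
Each $I_i$ lies in $N$ because $\cY/N$ is \'etale over $X$.
The quotient of $\cY$ by the normal subgroup generated by the $I_i$ is \'etale over $X$ in codimension one, hence \'etale by purity of the branch locus.
So this subgroup contains $N$.
As $N\ne1$ and $p^2\nmid|G|$, the $I_i$ have order $p$.
They form a conjugacy class, so Sylow's theorem gives the last assertion.
\end{proof}

We define the \emph{crossing locus} as the proper closed subset
\[
T=\bigcup_{i\ne j}\rho(Y_i\cap Y_j)\subset X_s .
\]

\subsection{Swan divisors}
Let $S$ be a smooth projective surface over an algebraically closed field.
A \emph{foliation} on $S$ is a saturated invertible subsheaf $\cL\subset\Omega^1_S$.
A local generator $\omega$ of $\cL$ has isolated zeros, which are the \emph{singular points} of the foliation.
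An integral curve $C\subset S$ is \emph{invariant} if $\omega$ pulls back to zero on its normalization.
If $f$ is a local equation of $C$, this is equivalent to $df\wedge\omega\in f\Omega^2_S$.

\begin{definition}\label{def-swan}
Assume that $S$ has characteristic $p$.
A \emph{Swan divisor} of a foliation $\cL$ is the divisor $\Delta$ of a nonzero global section of $\cL^{\otimes(p-1)}$ whose local expressions $e\cdot\omega^{\otimes(p-1)}$ satisfy
\begin{equation}\label{eq-closed}
d\omega=\frac{de}{e}\wedge\omega .
\end{equation}
\end{definition}

Equation \eqref{eq-closed} says that the form $e^{1/(p-1)}\omega$ is closed, so it does not depend on the choice of $\omega$.

\begin{remark}\label{rem-invariant}
The left-hand side of \eqref{eq-closed} is regular.
Therefore, a component of $\Delta$ whose multiplicity is prime to $p$ is invariant.
\end{remark}

\begin{proposition}\label{swan}
There is a foliation on $X_s$ with a Swan divisor whose support contains every curve in $T$.
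\end{proposition}
\begin{proof}
\emph{Step 1: construction of the form.}
Fix $i\in\Lambda$ and a generator $\sigma$ of $I_i$.
Let $R$ be the local ring of $\cY$ at the generic point of $Y_i$, and let $R_0=R^\sigma$.
Denote their residue fields by $\lambda\supset\lambda_0$, and put $\kappa=k(X_s)$.
The extension $\lambda_0/\kappa$ is Galois, and $\lambda/\lambda_0$ is purely inseparable of degree $p$.
Choose $x\in\lambda\setminus\lambda_0$ and a lift $\tilde x\in R$.
Then $R=R_0[\tilde x]$.

Define $r\ge1$ by $(\sigma\tilde x-\tilde x)R=\pi^rR$.
This is the ideal generated by $(\sigma-1)R$, so $r$ is independent of all choices.
The operator $(\sigma-1)/\pi^r$ induces a nonzero $\lambda_0$-linear derivation $\partial$ of $\lambda$.
Replacing $\sigma$ by $\sigma^a$ replaces $\partial$ by $a\partial$.
Set
\[
\beta=\frac{d(x^p)}{(\partial x)^p}\in\Omega^1_{\lambda_0/k}.
\]
This form is nonzero because $x^p\notin\lambda_0^p$.
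Expanding in powers of $x$, we find that
\begin{equation}\label{eq-beta}
d(w^p)=(\partial w)^p\,\beta\qquad\text{for all }w\in\lambda .
\end{equation}
In particular, $\beta$ does not depend on $x$.
It is also closed.
Indeed, for $u=(\partial x)^p$ the form $u\beta$ is exact, and $du$ is a multiple of $\beta$ by \eqref{eq-beta}.

The stabilizer of $Y_i$ normalizes $I_i$, so it multiplies $\partial$ and $\beta$ by elements of $\FF_p^\times$.
It surjects onto the Galois group of $\lambda_0/\kappa$.
Hence the line spanned by $\beta$ descends to $\kappa$ and defines a foliation $\cL$ on $X_s$, and $\beta^{\otimes(p-1)}$ is a rational section of $\cL^{\otimes(p-1)}$.
Since $G$ acts transitively on $\Lambda$, neither depends on $i$ or $\sigma$.
Locally, write $\beta=b\,\omega$ and $e=b^{p-1}\in\kappa$.
Then $de/e=-db/b$, so $d\beta=0$ gives \eqref{eq-closed}.
It remains to show that $e$ has nonnegative order along every curve, and positive order along the curves in $T$.

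\emph{Step 2: a perfect pairing.}
For $w\in\lambda$, let $[w]_x\in\lambda_0$ be the coefficient of $x^{p-1}$ when $w$ is written in the basis $1,x,\dots,x^{p-1}$.
Let $f$ be the minimal polynomial of $\tilde x$ over $R_0$.
Then $f'(\tilde x)=\prod_{a=1}^{p-1}(\tilde x-\sigma^a\tilde x)$ is $\pi^{r(p-1)}$ times a unit with reduction $-(\partial x)^{p-1}$.
Thus the different of $\cY/X$ is generated by $\pi^{r(p-1)}$ in codimension one.
The sheaf $\cB=\rho_*\cO_\cY$ is reflexive, so the functional
\[
\tau=\pi^{-r(p-1)}\Tr\colon\cB\longrightarrow\cO_X
\]
induces an isomorphism $\cB\simeq\cB^\vee$.
Moreover, $\cB$ is locally free outside finitely many closed points of $X_s$.
By Euler's formula for the traces of $\tilde x^j/f'(\tilde x)$, the reduction of $\tau$ is given on the factor $\lambda$ by
\begin{equation}\label{eq-trace}
w\longmapsto-\Tr_{\lambda_0/\kappa}\bigl[w\,(\partial x)^{p-1}\bigr]_x .
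\end{equation}

\emph{Step 3: the order along a curve.}
Let $C\subset X_s$ be an integral curve, and let $\omega$ generate $\cL$ near its generic point.
Choose a dense open subset $U\subset X_s\setminus C$ over which the preceding descriptions spread out.
That is, over $U$ the $Y_i$ are disjoint, each is obtained from a finite \'etale cover of $U$ by adjoining a $p$-th root $x$, the functions $\partial x$ and $e$ are units, and \eqref{eq-trace} holds.

Choose an arc $\gamma\colon\Spec k[[t]]\to X_s$ which is centered at a general point of $C$, is transversal to $C$, and for which $\gamma^*\omega$ is a unit times $dt$.
Its generic point maps to $U$.
We may assume that $\cB$ and all the $\rho_*\cO_{Y_i}$ are locally free at its center, over $X$ and $X_s$ respectively.
Then $O=\gamma^*\cB$ is a finite free $k[[t]]$-algebra which is its own dual with respect to $\tau$.

The algebra $O[1/t]$ is a product of algebras $F=F_0[x]$, where $F_0$ is a finite separable extension of $k((t))$ and $x^p\in F_0$.
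As $\gamma^*\omega\ne0$, we have $d(x^p)\ne0$ in $F_0$.
So $F$ is the field $F_0^{1/p}$.
Let $\widetilde O=\prod_F\cO_F$ be the normalization of $O$.
Its dual satisfies
\[
\widetilde O^\vee\subset O^\vee=O\subset\widetilde O,
\qquad\text{so}\qquad
\widetilde O^\vee=\prod_F\mathfrak m_F^{c_F}\quad\text{with }c_F\ge0 .
\]

We now compute $c_F$.
The form $dx/\partial x$ on $F$ does not depend on the generator $x$ of $F/F_0$.
The Cartier operator sends $w\,dx/\partial x$ to $[w(\partial x)^{p-1}]_x^{1/p}\,dx/\partial x$.
Hence $[w(\partial x)^{p-1}]_x$ does not depend on $x$ either.
The same is true of $d(x^p)/(\partial x)^p$, by the computation that gave \eqref{eq-beta}.
We may therefore replace $x$ by a uniformizer $z$ of $F$.
Then $z^p$ is a uniformizer of $F_0$, and $[-]_z$ defines a perfect pairing on $\cO_F$ over $\cO_{F_0}$.
Let $j=v_F(\partial z)$, and let $\delta=v_{F_0}(dt/d(z^p))\ge0$ be the exponent of the different of $F_0/k((t))$.
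From \eqref{eq-trace} and from $\beta=d(z^p)/(\partial z)^p$ we get
\[
c_F=-(p-1)j-p\delta\qquad\text{and}\qquad v_{F_0}(\beta/dt)=-j-\delta .
\]
Since $e$ is a unit times $(\beta/dt)^{p-1}$, it follows that
\[
v_{F_0}(e)=c_F+\delta\ge0 .
\]
So $e$ has nonnegative order along $C$.

If the order is zero, then every $c_F$ vanishes and $O=\widetilde O$ is normal.
By flatness, each point of $Y_i$ above the center of $\gamma$ lies on a branch of $\Spec O$ that maps to $Y_i$.
As the branches are disjoint, no such point lies on two of the $Y_i$.
Hence $C\not\subset T$.
\end{proof}

\section{Foliations with pseudoeffective conormal bundle}\label{sec-foliation}
The goal of this section is the following result.
It is the only place where $p$ needs to be large.

\begin{theorem}\label{semidefinite}
For all $n,d\ge1$ there is a number $p_0(n,d)\ge5$ with the following property.
Let $S\subset\PP^n$ be a smooth connected surface of degree at most $d$ over an algebraically closed field of characteristic $p>p_0(n,d)$.
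Then the support of every Swan divisor on $S$ is negative semidefinite.
\end{theorem}

\subsection{Characteristic zero}
Let $\cL$ be a foliation on a smooth complex projective surface $S$, and assume that the line bundle $\cL$ is pseudoeffective.
Every closed positive current in $c_1(\cL)$ is the curvature of a singular metric on $\cL$, locally given by $|\omega|^2=\exp(-\varphi)$ with $\varphi$ plurisubharmonic.
We use the following result of Demailly \cite[proof of the Main Theorem]{Dem02}: for every such metric, we have
\begin{equation}\label{eq-demailly}
d\omega+\partial\varphi\wedge\omega=0
\end{equation}
in the sense of currents.

In local coordinates, we can write $\omega=\iota_v(dz_1\wedge dz_2)$ for a holomorphic vector field $v$.
A singular point is \emph{elementary} if the linear part of $v$ at that point is not nilpotent.
Let $\cL\equiv P+D$ be the Zariski decomposition.
Thus $P$ is a nef $\QQ$-divisor, $D$ is an effective $\QQ$-divisor with negative definite support, and $P$ has degree zero on the components of $D$.
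Fix $m\ge1$ such that $mD$ is integral.

The next statement is essentially contained in the work of Touzet \cite{Tou13,Tou16}.
We include a proof of the form that we need.

\begin{proposition}\label{char-zero}
In this situation, the following hold.
\begin{enumerate}[label=\upshape{(\roman*)},leftmargin=*]
\item\label{cz-inv} If $C$ is an integral curve and $\cL-\varepsilon C$ is pseudoeffective for some $\varepsilon>0$, then $C$ is invariant.
\item\label{cz-square} We have $P^2=P\cdot\cL=0$.
\item\label{cz-alt} Assume that all singular points are elementary.
Then either $P$ is numerically equivalent to an effective $\QQ$-divisor (possibly zero), or for every local equation $f$ of $mD$ there is locally a regular $1$-form $\alpha$ with
\begin{equation}\label{eq-connection}
m\,d\omega+\frac{df}{f}\wedge\omega=\alpha\wedge\omega .
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
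\ref{cz-inv}.
Choose a closed positive current $\Theta\ge\varepsilon[C]$ in $c_1(\cL)$.
Applying $\bar\partial$ to \eqref{eq-demailly} gives $\Theta\wedge\omega=0$.
Hence the positive measure $[C]\wedge\sqrt{-1}\,\omega\wedge\bar\omega$ vanishes, and $C$ is invariant.

\ref{cz-square}.
If $P^2>0$, then $\cL$ is big, and every curve on $S$ is invariant by \ref{cz-inv}.
This is absurd.
So $P^2=0$, and $P\cdot\cL=P^2+P\cdot D=0$.

\ref{cz-alt}.
Assume that $P$ is not numerically equivalent to an effective $\QQ$-divisor.
We first find a closed positive current in $c_1(P)$ whose Lelong numbers all vanish.
Take any closed positive current in this class, with Siu decomposition $\sum_jc_j[C_j]+\Xi$.
If $\Xi=0$, then $P$ lies in the convex cone generated by finitely many of the $C_j$, because the N\'eron--Severi space has finite dimension.
The coefficients can then be chosen rational, contrary to our assumption.
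So $\Xi\ne0$.

On a surface, a closed positive current without divisorial part has a nef class, by Demailly's regularization theorem \cite{Dem92}.
Since $P$ is nef and $P^2=0$, we have $P\cdot\Xi=0$.
By the Hodge index theorem, the class of $\Xi$ is a positive multiple of $P$, and in particular $\Xi^2=0$.
Let $\nu$ be the Lelong number of $\Xi$ at a point.
The strict transform of $\Xi$ on the blowup of that point again has no divisorial part, and its square is $-\nu^2$.
Hence $\nu=0$.
After rescaling, $\Xi$ is the desired current.

Let $\psi$ be a local potential of $\Xi$.
Equation \eqref{eq-demailly} for the current $[D]+\Xi$ reads
\[
v(\psi)=-\theta,\qquad\text{where}\quad
d\omega+\frac1m\frac{df}{f}\wedge\omega=\theta\,dz_1\wedge dz_2 .
\]
The function $\theta=\operatorname{div}(v)+v(f)/(mf)$ is holomorphic, since the components of $D$ are invariant by \ref{cz-inv}.
We must show that $\theta$ lies in the ideal generated by the coefficients of $v$.
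This can be checked analytically, and it is clear away from the singular points.

Let $o$ be a singular point.
We claim that $\theta(o)=0$.
If not, multiply $v$ by a constant so that $\theta(o)=-1$.
As $\psi$ is real, we then have $(v+\bar v)(\psi)=-2\operatorname{Re}\theta\ge1$ near $o$.
The time-one flow $\phi$ of $v+\bar v$ fixes $o$, and it satisfies $\psi\circ\phi\ge\psi+1$ near $o$.
For some $c>1$, it maps each small ball of radius $t$ around $o$ into the ball of radius $ct$.
Hence the supremum $\Psi(t)$ of $\psi$ on the ball of radius $t$ satisfies $\Psi(ct)\ge\Psi(t)+1$ for small $t$.
This forces $\psi$ to have a positive Lelong number at $o$, and the claim follows.

Let $\lambda_1,\lambda_2$ be the eigenvalues of the linear part of $v$ at $o$.
The homogeneous part of $f$ of lowest degree is an eigenvector of this linear part, so $(v(f)/f)(o)=a_1\lambda_1+a_2\lambda_2$ with integers $a_1,a_2\ge0$.
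The claim gives
\[
(1+a_1/m)\lambda_1+(1+a_2/m)\lambda_2=0 .
\]
One eigenvalue is nonzero by assumption, so both are.
Thus the coefficients of $v$ generate the maximal ideal at $o$, and this ideal contains $\theta$.
\end{proof}

\subsection{Large characteristic}
Equation \eqref{eq-connection} is algebraic, and in characteristic $p$ it yields a congruence.

\begin{lemma}\label{congruence}
Let $\cL$ be a foliation on a smooth projective surface over an algebraically closed field of characteristic $p$.
Let $mD$ be an effective divisor whose local equations $f$ satisfy \eqref{eq-connection}.
Then the degree of $\cL^{\otimes m}(-mD)$ on every invariant curve is divisible by $p$.
\end{lemma}
\begin{proof}
Let $\gamma\colon\widetilde C\to S$ be the normalization of an invariant curve.
The form $\alpha$ in \eqref{eq-connection} is unique up to a regular multiple of $\omega$, so $\gamma^*\alpha$ is unique.
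Multiplying $\omega$ and $f$ by units $u$ and $u'$ adds $d\log(u^mu')$ to $\alpha$.
It also multiplies the local generator $f\omega^{\otimes m}$ of $\cL^{\otimes m}(-mD)$ by $u^mu'$.
Thus the forms $\gamma^*\alpha$ define a regular connection on the pullback of this line bundle to $\widetilde C$.
By the residue theorem, its degree is zero in the base field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{semidefinite}]
Let $\Delta$ be a Swan divisor of a foliation $\cL$ on $S$, and let $\Delta'$ be the reduced sum of its noninvariant components.
By Remark~\ref{rem-invariant}, we have $p\Delta'\le\Delta$.
Since $\Delta\equiv(p-1)\cL$, the class $\cL-\Delta'$ is represented by an effective $\QQ$-divisor.

\emph{Step 1: passage to characteristic zero.}
The surfaces $S$ form a bounded family over $\ZZ$ \cite[Exp.~XIII, Cor.~6.11]{SGA6}.
The saturated subsheaves $\cL\subset\Omega^1_S$ have nonnegative degree, so they form a bounded family as well \cite[Lem.~2.5]{Gro61}.
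The same then holds for the reduced divisors $\Delta'$, whose degree is at most that of $\cL$.
Thus all the triples $(S,\cL,\Delta')$, in all positive characteristics, are geometric fibers of a family over a scheme $Q$ of finite type over $\ZZ$.

Call a point of $Q$ \emph{bad} if it arises from a Swan divisor whose support is not negative semidefinite.
Suppose that there are bad points in infinitely many characteristics.
Replacing $Q$ by an irreducible component of their closure, we may assume that $Q$ is integral, that it dominates $\Spec\ZZ$, and that the bad points are dense.
These properties persist when we replace $Q$ by a nonempty integral scheme that is \'etale over it.
We do so freely in order to spread out objects from the geometric generic fiber, which we view as a complex surface.

Every ample class on the geometric generic fiber spreads out to a relatively ample class.
Its intersection with $\cL-\Delta'$ can be computed at a bad point, so it is nonnegative.
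Hence $\cL-\Delta'$ is pseudoeffective on the geometric generic fiber.
By Proposition~\ref{char-zero}.\ref{cz-inv}, the components of $\Delta'$ are invariant there, and hence on all fibers after shrinking $Q$.
This means that $\Delta'=0$.

By Seidenberg's theorem \cite{Sei68}, there is a sequence $\varpi\colon S_1\to S$ of blowups of singular points on the geometric generic fiber after which all singular points are elementary.
The induced foliation is $\cL_1=\varpi^*\cL(E)$, where $E$ is an effective divisor whose support is the entire exceptional locus.
So $\cL_1$ is pseudoeffective, and the exceptional curves are invariant by Proposition~\ref{char-zero}.\ref{cz-inv}.

Let $\cL_1\equiv P+D$ be the Zariski decomposition, with $mD$ integral.
Choose an ample divisor $h$ on $S_1$ and a rational number $\varepsilon>0$ with $m\varepsilon(\cL_1\cdot h)\le1$.
We spread out $S_1$, $\cL_1$, $E$, $D$ and $h$.
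We may assume that the following persist on all geometric fibers: the invariance of the exceptional curves, the negative definiteness of $\Supp D$, the ampleness of $h$ and $P+\varepsilon h$, and whichever alternative holds in Proposition~\ref{char-zero}.\ref{cz-alt}.
In the first alternative, we also arrange that the components of the effective divisor remain integral.

\emph{Step 2: the contradiction at a bad point.}
Consider the fiber at a bad point, with its Swan divisor $\Delta$.
The effective divisor
\[
\Delta_1=\varpi^*\Delta+(p-1)E\equiv(p-1)\cL_1
\]
has only invariant components.
We claim that $P\cdot C\ge0$ for each of its components $C$.

In the first alternative, $P$ is numerically an effective divisor and has degree zero on the components of that divisor.
So $P$ is nef on our fiber.
In the second alternative, the ampleness of $P+\varepsilon h$ gives
\[
mP\cdot C>-m\varepsilon\,(h\cdot C)\ge-m\varepsilon\,(h\cdot\Delta_1)\ge-(p-1).
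\]
The integer $mP\cdot C$ is divisible by $p$ by Lemma~\ref{congruence}, so it is nonnegative.
This proves the claim.

Since $P\cdot\Delta_1=(p-1)P\cdot\cL_1=0$, every component of $\Delta_1$ is orthogonal to $P$.
If $P\not\equiv0$, then $P^2=0$ and the Hodge index theorem show that $\Supp\Delta_1$ is negative semidefinite.
If $P\equiv0$, write $\Delta_1-(p-1)D=D_+-D_-$ with effective $D_\pm$ that have no common component.
Then $D_+\equiv D_-$, so $D_-^2=D_+\cdot D_-\ge0$.
As $D_-$ is supported on the negative definite set $\Supp D$, we get $D_-=0$ and then $D_+=0$.
So $\Supp\Delta_1=\Supp D$ is negative definite.

The pullback of a divisor supported on $\Delta$ is supported on $\Delta_1$.
In both cases $\Supp\Delta$ is therefore negative semidefinite, which contradicts the choice of the point.
\end{proof}

\section{A curve in the special fiber}\label{sec-curve}
We return to the setting of Section~\ref{sec-model}, and we fix a prime $\ell\ne p$.
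In this section, we prove the following dichotomy.

\begin{theorem}\label{dichotomy}
Assume that $p\ge5$ and that the crossing locus $T$ is negative semidefinite.
Let $H\subset G$ be a subgroup that is generated by elements of order $p$ and has order greater than $p$.
Then at least one of the following holds.
\begin{enumerate}[label=\upshape{(\roman*)},leftmargin=*]
\item\label{di-psl} The group $H$ surjects onto $\PSL_2(\FF_p)$.
\item\label{di-coh} There is an $H$-stable subspace $V\subset\Hh^1(Y,\QQ_\ell)$ on which $H$ acts nontrivially, such that the cup product $\bigwedge^2V\to\Hh^2(Y,\QQ_\ell)$ has rank at most one.
\end{enumerate}
\end{theorem}

We keep these assumptions throughout the section.
By Lemma~\ref{inertia}, the group $H$ contains some $I_i$.
Let $J\subset\Lambda$ be the $H$-orbit of this index.
By Sylow's theorem, the groups $I_i$ with $i\in J$ are all the subgroups of $H$ of order $p$.
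In particular, they generate $H$, and $|J|\ge2$.

\subsection{Vertical divisors}
By a \emph{model}, we mean a normal integral projective $\cO_K$-scheme $\cW$ on which every Weil divisor is $\QQ$-Cartier, together with an action of $H$ and an equivariant birational morphism $\mu\colon\cW\to\cY$.

Every $H$-equivariant projective modification $\cY'$ of $\cY$ is dominated by a model.
Indeed, de Jong's theorem on Galois alterations \cite[Thm.~5.13, Cor.~5.15]{dJ97} provides a projective alteration $\cY''\to\cY'$ with regular source, on which a finite group $H'$ acts compatibly with a surjection $H'\to H$, such that $\cY''/H'\to\cY'/H$ is generically purely inseparable.
Our function fields have characteristic $0$, so the quotient of $\cY''$ by $\ker(H'\to H)$ is birational to $\cY'$.
Its Weil divisors are $\QQ$-Cartier, as one sees by taking norms.

For a model $\cW$, write its special fiber as $\cW_s=\sum_vm_vW_v$, and let $W=\bigcup_vW_v$ be the underlying reduced scheme.
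It is connected.
Fix an ample class $h$ on $\cW$ that is invariant under $H$.
For $\QQ$-line bundles $\alpha,\alpha'$ on $W$, put
\[
\langle\alpha,\alpha'\rangle=\sum_vm_v\,(\alpha\cdot\alpha')_{W_v}.
\]
A \emph{vertical divisor} is a rational combination $\Phi=\sum_vc_vW_v$.
We use the same letter for the $\QQ$-line bundle that it defines on $W$.
The following lemma is a variant of the local Hodge index theorem; compare \cite[\S2]{YZ17}.
Note that $\alpha$ need not extend to $\cW$.

\begin{lemma}\label{hodge}
Let $\alpha$ be a $\QQ$-line bundle on $W$.
\begin{enumerate}[label=\upshape{(\roman*)},leftmargin=*]
\item\label{ho-orth} Every vertical divisor $\Phi$ satisfies $\langle\Phi,\alpha\rangle=0$.
\item\label{ho-zar} Every vertical divisor $\Phi=\sum c_vW_v$ satisfies $\sum_vc_v(\Phi\cdot h)_{W_v}\le0$, with equality only for multiples of $\cW_s$.
\item\label{ho-index} If $\langle\alpha,h\rangle=0$, then $\langle\alpha,\alpha\rangle\le0$.
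If moreover $\langle\alpha,\alpha\rangle=0$, then $\alpha\equiv\Phi$ for a vertical divisor $\Phi$, which is unique up to multiples of $\cW_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
The intersection of $\QQ$-Cartier divisors is commutative, so $(W_v\cdot\alpha)_{W_w}=(W_w\cdot\alpha)_{W_v}$.
Since $\cW_s$ is principal, multiplying by $m_w$ and summing over $w$ gives \ref{ho-orth}.

The symmetric matrix $a_{vw}=(W_v\cdot h)_{W_w}$ annihilates the vector $(m_v)$.
For $v\ne w$, the entry $a_{vw}$ is nonnegative, and it is positive when $W_v$ meets $W_w$, because $W_v$ is $\QQ$-Cartier.
So the sum in \ref{ho-zar} equals
\[
-\sum_{v<w}a_{vw}m_vm_w\Bigl(\frac{c_v}{m_v}-\frac{c_w}{m_w}\Bigr)^2,
\]
and \ref{ho-zar} follows from the connectedness of $W$.

By \ref{ho-zar}, the image of the matrix $(a_{vw})$ is the hyperplane orthogonal to $(m_v)$.
If $\langle\alpha,h\rangle=0$, we can therefore find $\Phi$ with $((\alpha-\Phi)\cdot h)_{W_v}=0$ for all $v$.
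The Hodge index theorem on a resolution of $W_v$ gives $(\alpha-\Phi)^2_{W_v}\le0$, with equality only if $\alpha-\Phi$ is numerically trivial on $W_v$.
Now \ref{ho-index} follows, since $\langle\alpha,\alpha\rangle=\langle\alpha-\Phi,\alpha-\Phi\rangle$ by \ref{ho-orth}.
The uniqueness follows from \ref{ho-zar}.
\end{proof}

\begin{construction}\label{glue}
Let $A$ be a line bundle on $X_s$ of degree zero on every curve in $T$.
For $i\in J$, let $Y^i$ be the union of all components of $\cY_s$ other than $Y_i$.
The pullback of $A$ to the scheme $Y_i\cap Y^i$ is numerically trivial, hence torsion.
After replacing $A$ by a positive multiple, we can glue $\rho^*A$ on $Y_i$ to the trivial bundle on $Y^i$.
This gives a line bundle on $\cY_s$.
For any model $\cW$, we denote its pullback to $W$ by $A_i$.

The group $H$ permutes the numerical classes of the $A_i$.
So $\langle A_i,h\rangle$ does not depend on $i\in J$.
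The only components of $W$ with two-dimensional image in $\cY_s$ are the strict transforms of the components of $\cY_s$, and these have multiplicity one.
Hence
\begin{equation}\label{eq-orthogonal}
\langle A_i,A_i\rangle=\deg(Y_i/X_s)\cdot A^2
\qquad\text{and}\qquad
\langle A_i,A_j\rangle=0\quad\text{for }i\ne j .
\end{equation}
\end{construction}

\begin{lemma}\label{null}
There is a nonzero effective divisor $A$ supported on $T$ which has degree zero on every curve in $T$.
\end{lemma}
\begin{proof}
Suppose that $T$ is negative definite; this includes the case where it is finite.
Then there is a line bundle $A$ with $A^2>0$ which is orthogonal to the curves in $T$.
For distinct $i,j\in J$, the class $A_i-A_j$ is orthogonal to $h$ and has positive square by \eqref{eq-orthogonal}.
This contradicts Lemma~\ref{hodge}.\ref{ho-index}.

So $T$ supports a nonzero divisor of square zero.
Replacing its coefficients by their absolute values does not decrease the square.
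We obtain an effective divisor of square zero, and by semidefiniteness it lies in the kernel of the intersection matrix of $T$.
\end{proof}

From now on, we apply Construction~\ref{glue} to this divisor $A$.
It is nef and $A^2=0$.
Thus the $A_i$ are nef, all $\langle A_i,A_j\rangle$ vanish, and $\langle A_i,h\rangle>0$.
Moreover, $A_i\not\equiv A_j$ for $i\ne j$, as one sees on the strict transform of $Y_i$.

\subsection{Construction of the curve}
\begin{proposition}\label{curve}
There are a model $\cW$, a connected reduced projective curve $B$ over $k$ with an action of $H$, and an equivariant surjection $f\colon W\to B$ with connected fibers.
Moreover, there are closed subsets $B_i\subset B$, indexed by $i\in J$, such that:
\begin{enumerate}[label=\upshape{(\roman*)},leftmargin=*]
\item\label{cu-equiv} $gB_i=B_{gi}$ for all $g\in H$;
\item\label{cu-conn} each $B_i$ is connected and meets every irreducible component of $B$;
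\item\label{cu-empty} no point lies on all the $B_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a nef class.}
Start with any model, and let $\bar A$ be the average of the $A_i$ over $i\in J$.
By Lemma~\ref{hodge}.\ref{ho-index}, there are vertical divisors $\Phi_i$ with
\[
A_i-\bar A\equiv\Phi_i .
\]
We make $\Phi_i=\sum c_vW_v$ unique by requiring $\sum c_v(h^2)_{W_v}=0$.
Then $g\Phi_i=\Phi_{gi}$ for $g\in H$, and $\sum_i\Phi_i=0$.
These relations persist on every model that dominates the given one.

Choose $a\ge1$ such that all $a\Phi_i$ are Cartier.
After passing to a higher model, we may assume that the fractional ideal $\sum_i\cO(a\Phi_i)$ is invertible.
Write it as $\cO(a\Phi)$, where $\Phi$ is an $H$-invariant vertical divisor.
The divisors $E_i=\Phi-\Phi_i$ are effective, they are permuted by $H$, and their supports have no common point.
Put $M=\bar A+\Phi$.
Its numerical class is $H$-invariant, and
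\begin{equation}\label{eq-M}
M\equiv A_i+E_i\qquad\text{for all }i\in J .
\end{equation}
No integral curve lies in all the $E_i$, so $M$ is nef.
By Lemma~\ref{hodge}.\ref{ho-orth}, we have $\langle M,M\rangle=0$ and $\langle M,h\rangle>0$.

\emph{Step 2: the support of $E_i$.}
Fix $i\in J$, and let $U=\mu^{-1}(\cY\setminus Y^i)$.
The set $U\cap W$ is connected, since $\mu$ is proper with connected fibers and $Y_i\setminus Y^i$ is irreducible.
The bundle $A_i$ is trivial on every component of $W$ that does not meet $U$.
We claim that $U\cap W\subset\Supp E_i$.

For $j\in J$, let $b_j$ be the coefficient of the strict transform of $Y_i$ in $\Phi_j$.
On $U$, the divisor $\Phi_j-b_j\cW_s$ is exceptional for $\mu$ and numerically trivial on the fibers of $\mu$.
By the negativity lemma (\cite[Lem.~3.39]{KM98}; see \cite[\S2]{BMP23} for excellent schemes), it vanishes on $U$.
Hence $E_i=(\max_jb_j-b_i)\cW_s$ on $U$.
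As $\sum_jb_j=0$, it suffices to show that $b_i<0$.

Let $t$ be the largest rational number such that $\Phi_i-t\cW_s$ is effective.
Since $H$ permutes the $\Phi_j$ transitively and the $A_j$ are numerically distinct, $\Phi_i$ is not a multiple of $\cW_s$.
We also have $t<0$, because otherwise the $\Phi_j$ would be nonzero effective divisors with sum zero.
By connectedness, some component $W_v$ meets the support of $\Phi_i-t\cW_s$ without lying in it.
Then $(\Phi_i\cdot h)_{W_v}>0$.
As $\bar A$ is nef, we get $(A_i\cdot h)_{W_v}>0$.
So $W_v$ meets $U$, and $b_i=t<0$.
This proves the claim.

Next, we show that $\Supp E_i$ is connected.
Otherwise, it has a connected component that does not meet $U$.
Let $E'$ be the corresponding part of $E_i$.
By \eqref{eq-M}, the divisor $E'$ is numerically equivalent to the nef class $M$ on each of its own components.
Lemma~\ref{hodge}.\ref{ho-zar} then shows that $E'$ is a positive multiple of $\cW_s$, which is absurd.

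\emph{Step 3: the morphism.}
Let $W'$ be the union of the components of $W$ that do not lie in $E_i$.
By Step 2, they do not meet $U$.
So $M-E_i$ is numerically trivial on $W'$, hence torsion.
Thus a positive multiple of $M$ has a section on $W'$ whose zero set is $W'\cap\Supp E_i$.
A large power of this section extends by zero to $W$.
Consequently, a common positive multiple of $M$ has sections $s_i$ on $W$, for $i\in J$, with zero sets $\Supp E_i$.

These sections have no common zero, so they define a morphism from $W$ to a projective space.
Let $f\colon W\to B$ be its Stein factorization.
Since $M$ is nef with $\langle M,M\rangle=0$ and $\langle M,h\rangle>0$, the scheme $B$ has dimension one.
The map $f$ contracts exactly the curves on which $M$ has degree zero.
Hence $H$ permutes its fibers, and the action descends to $B$ because $\cO_B=f_*\cO_W$.
Each $s_i$ comes from a section of an ample line bundle on $B$.
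Its zero set $B_i=f(\Supp E_i)$ has the required properties.
\end{proof}

\subsection{Cohomology of the curve}
\begin{lemma}\label{cohomology}
There is an $H$-equivariant injection $\Hh^1(B,\QQ_\ell)\to\Hh^1(Y,\QQ_\ell)$, and the cup product has rank at most one on its image.
\end{lemma}
\begin{proof}
Consider the multiplicative maps
\[
\Hh^*(B,\QQ_\ell)\longrightarrow\Hh^*(W,\QQ_\ell)\simeq\Hh^*(\cW,\QQ_\ell)\longrightarrow\Hh^*(\cW_\geta,\QQ_\ell)\longleftarrow\Hh^*(Y,\QQ_\ell).
\]
The first map is injective in degree one because $f$ has connected fibers.
Since $\cW$ is normal, the map $\pi_1(\cW_K)\to\pi_1(\cW)$ is surjective.
Since $\cW_s$ has a component of multiplicity one, $\cW$ has a section over the strictly henselian ring $\cO_K$.
So $\pi_1(\cW_\geta)\to\pi_1(\cW)$ is also surjective, and the second map is injective in degree one.
Finally, $\cW_\geta\to Y$ is a proper birational morphism from a normal surface to a smooth one.
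Thus the last map is bijective in degree one and injective in degree two.

It remains to show that the image of $\Hh^2(B,\QQ_\ell)$ in $\Hh^2(\cW_\geta,\QQ_\ell)$ has dimension at most one.
The source is spanned by Chern classes of line bundles.
Let $\alpha$ be the pullback to $W$ of a $\QQ$-line bundle on $B$, and assume the single linear condition $\langle\alpha,h\rangle=0$.
As $B$ is a curve, $\langle\alpha,\alpha\rangle=0$.
By Lemma~\ref{hodge}.\ref{ho-index}, $\alpha$ differs from a vertical divisor by a numerically trivial class, which is torsion.
Hence the Chern class of $\alpha$ maps to zero on $\cW_\geta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
If $H$ acts nontrivially on $\Hh^1(B,\QQ_\ell)$, then \ref{di-coh} holds by Lemma~\ref{cohomology}.
So assume that it acts trivially.
We first show that $H$ stabilizes an irreducible component of $B$.

Let $\Gamma$ be the bipartite incidence graph whose vertices are the irreducible components of $B$ and the points that lie on at least two components.
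The space $\Hh^1(\Gamma,\QQ_\ell)$ embeds equivariantly in $\Hh^1(B,\QQ_\ell)$, so $H$ fixes every $1$-cycle of $\Gamma$.
For $i\in J$, the group $I_i$ acts trivially on the strict transform of $Y_i$.
It therefore fixes a point of $B$, and hence a vertex $v$ of $\Gamma$.

Suppose that $\Gamma$ contains an oriented circuit $c$.
Then $H$ preserves $c$ and acts on it by rotations.
Assume that a generator $\sigma$ of $I_i$ rotates $c$ by $j/p$ of a full turn, with $0<j<p$.
Let $\gamma$ be a path from $v$ to a vertex $w$ of $c$, and let $a$ be the arc of $c$ from $w$ to $\sigma w$.
The $1$-cycle $z=\gamma+a-\sigma\gamma$ satisfies
\[
pz=\sum_{e=0}^{p-1}\sigma^ez=\sum_{e=0}^{p-1}\sigma^ea=jc,
\]
which is impossible.
So every $I_i$ fixes $c$ pointwise, and $H$ stabilizes the components of $B$ that occur in $c$.

Suppose now that $\Gamma$ is a tree.
Then $H$ fixes a vertex.
If this vertex is a point $b\in B$, then $b$ lies on no $B_i$, by parts \ref{cu-equiv} and \ref{cu-empty} of Proposition~\ref{curve}.
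But $B\setminus\{b\}$ is disconnected, and $B_i$ meets each of its connected components.
This contradicts the connectedness of $B_i$.
So the fixed vertex is a component.

Let $B'$ be an $H$-stable component, and let $\bar H$ be the image of $H$ in the automorphism group of its normalization $\widetilde B'$.
If $|\bar H|\le p$, then $\bar H$ is the image of $I_i$, which stabilizes $B_i$.
In that case the nonempty set $B'\cap B_i$ is $H$-stable, so it lies in every $B_j$.
This contradicts Proposition~\ref{curve}.\ref{cu-empty}.
Hence $|\bar H|>p$.
Since $\bar H$ is generated by elements of order $p$ and $p^2\nmid|\bar H|$, it is not abelian.

The group $\bar H$ acts trivially on $\Hh^1(\widetilde B',\QQ_\ell)$, which is a quotient of $\Hh^1(B,\QQ_\ell)$.
An automorphism with this property is the identity if the genus is at least two, and a translation if the genus is one.
So $\widetilde B'\simeq\PP^1_k$ and $\bar H\subset\PGL_2(k)$.
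For $p\ge5$, Dickson's classification \cite[II.8.27]{Hup67} says that a finite subgroup of $\PGL_2(k)$ of order divisible by $p$ either has a normal Sylow $p$-subgroup, or is isomorphic to $\PSL_2(\FF_q)$ or $\PGL_2(\FF_q)$ for a power $q$ of $p$.
The properties of $\bar H$ leave only $\PSL_2(\FF_p)$.
Thus \ref{di-psl} holds.
\end{proof}

\section{Proof of the main theorems}\label{sec-proof}
\subsection{Fibrations in characteristic zero}
We call a morphism a \emph{fibration} if it is a surjection with connected fibers onto a smooth projective curve of genus at least two.
We use Catanese's form of the Castelnuovo--de Franchis theorem \cite[Thm.~1.10]{Cat91}.
It says that for a compact K\"ahler manifold $Y$, every subspace of $\Hh^1(Y,\CC)$ of dimension at least two on which the cup product vanishes lies in $f^*\Hh^1(C,\CC)$ for some fibration $f\colon Y\to C$.

The following statement contains both main theorems.
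We let $p_0(n,d)$ be as in Theorem~\ref{semidefinite}.

\begin{theorem}\label{general}
Let $X\subset\PP^n_{\cO_K}$ be a connected smooth closed subscheme of degree at most $d$, with $p>p_0(n,d)$.
Let $Y\to X_\geta$ be a $G$-cover with bad reduction and $p^2\nmid|G|$.
Then the vanishing subgroup is generated by all elements of order $p$ in $G$.
Moreover, let $H\subset G$ be a subgroup that is generated by elements of order $p$ and has order greater than $p$.
Then either $H$ surjects onto $\PSL_2(\FF_p)$, or there is a fibration $Y\to C$ which is equivariant for a nontrivial action of $H$ on $C$.
\end{theorem}
\begin{proof}
If $X$ has relative dimension one, the proof of Lemma~\ref{inertia} gives the first assertion.
Since $H$ is not abelian, the genus is at least two, and we can take $C=Y$.

Assume that the relative dimension is at least two.
By Bertini's theorem over $k$, there is a linear section $X'\subset X$ which is smooth of relative dimension two over $\cO_K$.
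By the Lefschetz theorem \cite[Exp.~XII, Cor.~3.5]{SGA2}, the inclusion induces isomorphisms on the fundamental groups of both geometric fibers.
So the restriction $Y'$ of $Y$ is a $G$-cover with the same vanishing subgroup.
Lemma~\ref{inertia} now gives the first assertion.

The crossing locus of $Y'$ is negative semidefinite by Proposition~\ref{swan} and Theorem~\ref{semidefinite}.
Hence Theorem~\ref{dichotomy} applies to $Y'$, and we may assume that its second alternative holds.
Restriction from $Y$ to $Y'$ is bijective on $\Hh^1$ and injective on $\Hh^2$.
So we obtain an $H$-stable subspace $V\subset\Hh^1(Y,\QQ_\ell)$ with nontrivial action, on which the cup product has rank at most one.
We take $\ell$ to be a primitive root modulo $p$.
Some element of order $p$ acts nontrivially on $V$, so $\dim V\ge p-1\ge3$.

Extend scalars along an embedding $\QQ_\ell\subset\CC$.
The cup product on $V$ is given by a single alternating form.
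Thus every nonzero $v\in V$ lies in an isotropic plane, and hence in $f^*\Hh^1(C,\CC)$ for some fibration $f\colon Y\to C$.
This fibration is determined by $v$.
Indeed, if the sub-Hodge structures attached to two fibrations intersect nontrivially, they share a nonzero holomorphic $1$-form, so the two fibrations have the same fibers.
It follows that orthogonal nonzero vectors determine the same fibration.
Since $\dim V\ge3$, any two vectors are orthogonal to a common nonzero vector.
Hence there is a unique fibration $f$ with $V\subset f^*\Hh^1(C,\CC)$.
By uniqueness, the action of $H$ descends to $C$.
It is nontrivial there because it is nontrivial on $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $N$ be the vanishing subgroup, and assume that it is nontrivial.
By Theorem~\ref{general}, it is generated by elements of order $p$, so we may assume that $|N|>p$.
Since $Y$ has no fibration, the same theorem shows that $N$ surjects onto $\PSL_2(\FF_p)$.
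The kernel $N_0$ has order prime to $p$.

Let $I\subset N$ be a subgroup of order $p$, and let $H$ be generated by the elements of order $p$ in $N_0I$.
The composition factors of $H$ have order $p$ or order prime to $p$, so $H$ does not surject onto $\PSL_2(\FF_p)$.
Theorem~\ref{general} therefore forces $H=I$.
Thus $N_0$ normalizes $I$, and $[N_0,I]\subset N_0\cap I=1$.
As the subgroups $I$ generate $N$, the group $N_0$ is central in $N$.

The group $[N,N]$ surjects onto $\PSL_2(\FF_p)$, so it has index prime to $p$ in $N$.
Hence it contains every $I$, and $N$ is perfect.
The Schur multiplier of $\PSL_2(\FF_p)$ has order two for $p\ge5$.
We conclude that $N$ is $\PSL_2(\FF_p)$ or $\SL_2(\FF_p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-simple}]
If the cover has bad reduction, its vanishing subgroup is all of $G$.
Apply Theorem~\ref{general} with $H=G$.
Since $G$ is simple, a surjection onto $\PSL_2(\FF_p)$ is an isomorphism, and a nontrivial action on a curve is faithful.
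\end{proof}

\begin{proof}[Proof of Corollary~\ref{main-cor}]
No finite \'etale cover of $V_{\overline\QQ}$ maps onto a curve of positive genus.
By Theorem~\ref{main}, it only remains to exclude, for large $p$, a normal subgroup $N\subset G$ of order $p$.

The group $\Pi=\pi_1(V_{\overline\QQ})$ is topologically finitely generated, and all its open subgroups have finite abelianization.
So its closed commutator subgroup $\Pi'$ is open, and we may assume that $p$ divides neither $|\Pi^{\mathrm{ab}}|$ nor $|(\Pi')^{\mathrm{ab}}|$.
Then $N\subset[G,G]$.
The automorphism group of $N$ is abelian, so $N$ is a central Sylow subgroup of $[G,G]$.
By Burnside's transfer theorem, $[G,G]$ has a quotient of order $p$.
This is impossible, because $[G,G]$ is a quotient of $\Pi'$.
\end{proof}

\begin{remark}\label{rem-small-p}
If the support of a Swan divisor of $\cL$ is not negative semidefinite, then it carries an effective divisor of positive square, so $\cL$ is big.
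Hence Theorem~\ref{semidefinite} is not needed when $X_s$ is a surface for which $\Omega^1_{X_s}$ has no big invertible subsheaf.
For such $X$, the proofs above give Theorems~\ref{main}, \ref{main-simple} and~\ref{general} for all $p\ge5$.
\end{remark}

\subsection{Quaternionic Shimura surfaces}\label{sec-example}
We close with the details of Example~\ref{ex-shimura}.
The use of Serre--Tate coordinates follows \cite{FKW21}.

Let $F$ be a real quadratic field, and choose a quaternion division algebra over $F$ that is split at both real places.
Let $\Gamma$ be the group of elements of a maximal order that have reduced norm one and are congruent to $1$ modulo $3$.
The quotient $V$ of the product of two upper half-planes by $\Gamma$ is a smooth projective surface.
All its finite \'etale covers have first Betti number zero \cite{MS63}.
It is a connected component of a Shimura variety of PEL type with reflex field $\QQ$.
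In particular, it is defined over a number field and carries a universal abelian scheme $\cA$.

Let $p$ be a large prime, and let $\mathfrak q$ be a prime of $F$ above $p$.
By strong approximation, the geometric monodromy group of $\cA[\mathfrak q]$ is $\SL_2(\cO_F/\mathfrak q)$.
The ordinary locus is dense in the special fiber at any place above $p$ \cite{Wed99}.
By Serre--Tate theory, the residue polydisk of an ordinary point is the generic fiber of a formal torus, and trivializing $\cA[\mathfrak q]$ over it requires a $p$-th root of a coordinate.
So the geometric monodromy over this polydisk contains a nontrivial unipotent element.

A cover with good reduction splits over every residue polydisk.
Hence the vanishing subgroup contains this unipotent element, and being normal it is all of $\SL_2(\cO_F/\mathfrak q)$.
The same follows for the quotient $\PSL_2(\cO_F/\mathfrak q)$.
The field $\cO_F/\mathfrak q$ is $\FF_p$ when $p$ splits in $F$, and it is $\FF_{p^2}$ when $p$ is inert.

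\begin{thebibliography}{BMP+23}

\bibitem[BMP+23]{BMP23}
B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{138} (2023).

\bibitem[Cat91]{Cat91}
F.~Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. \textbf{104} (1991).

\bibitem[CS08]{CS08}
K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008).

\bibitem[Dem92]{Dem92}
J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[Dem02]{Dem02}
J.-P. Demailly, \emph{On the Frobenius integrability of certain holomorphic $p$-forms}, Complex geometry (G\"ottingen, 2000), Springer, 2002.

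\bibitem[dJ97]{dJ97}
A.~J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997).

\bibitem[Epp73]{Epp73}
H.~P. Epp, \emph{Eliminating wild ramification}, Invent. Math. \textbf{19} (1973).

\bibitem[FKW21]{FKW21}
B.~Farb, M.~Kisin, and J.~Wolfson, \emph{The essential dimension of congruence covers}, Compos. Math. \textbf{157} (2021).

\bibitem[Gro61]{Gro61}
A.~Grothendieck, \emph{Techniques de construction et th\'eor\`emes d'existence en g\'eom\'etrie alg\'ebrique IV: les sch\'emas de Hilbert}, S\'eminaire Bourbaki, Exp.~221, 1961.

\bibitem[GS92]{GS92}
M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{76} (1992).

\bibitem[Hup67]{Hup67}
B.~Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem[Kat89]{Kat89}
K.~Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, Algebraic $K$-theory and algebraic number theory, Contemp. Math. \textbf{83}, 1989.

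\bibitem[Kee99]{Kee99}
S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. (2) \textbf{149} (1999).

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[MS63]{MS63}
Y.~Matsushima and G.~Shimura, \emph{On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes}, Ann. of Math. (2) \textbf{78} (1963).

\bibitem[Obu17]{Obu17}
A.~Obus, \emph{Good reduction of three-point Galois covers}, Algebr. Geom. \textbf{4} (2017).

\bibitem[Per06]{Per06}
J.~V. Pereira, \emph{Fibrations, divisors and transcendental leaves}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[Ray79]{Ray79}
M.~Raynaud, \emph{``$p$-torsion'' du sch\'ema de Picard}, Ast\'erisque \textbf{64} (1979).

\bibitem[Ray99]{Ray99}
M.~Raynaud, \emph{Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{32} (1999).

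\bibitem[Sei68]{Sei68}
A.~Seidenberg, \emph{Reduction of singularities of the differential equation $A\,dy=B\,dx$}, Amer. J. Math. \textbf{90} (1968).

\bibitem[SGA1]{SGA1}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem[SGA2]{SGA2}
A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[SGA6]{SGA6}
P.~Berthelot, A.~Grothendieck, and L.~Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. \textbf{225}, Springer, 1971.

\bibitem[Tot00]{Tot00}
B.~Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. \textbf{48} (2000).

\bibitem[Tou13]{Tou13}
F.~Touzet, \emph{Uniformisation de l'espace des feuilles de certains feuilletages de codimension un}, Bull. Braz. Math. Soc. \textbf{44} (2013).

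\bibitem[Tou16]{Tou16}
F.~Touzet, \emph{On the structure of codimension 1 foliations with pseudoeffective conormal bundle}, Foliation theory in algebraic geometry, Simons Symposia, Springer, 2016.

\bibitem[Wed99]{Wed99}
T.~Wedhorn, \emph{Ordinariness in good reductions of Shimura varieties of PEL-type}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{32} (1999).

\bibitem[Wew03]{Wew03}
S.~Wewers, \emph{Three point covers with bad reduction}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[YZ17]{YZ17}
X.~Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017).

\end{thebibliography}

\end{document}
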